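# Exact Recovery at the Information Threshold on Every Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recovering binary labels from noisy pairwise comparisons is a basic problem in community detection, synchronization and coding. Efficient algorithms are known to match the maximum likelihood estimator when the comparisons lie on a complete, random or geometric graph. For general graphs, existing guarantees require expansion or fall short of the information threshold.

We prove that this problem has no statistical–computational gap on any graph. For each $\delta>0$ we give one polynomial-time algorithm such that, for every measurement graph and every collection of known edge channels,
$$\mathbb P(\hat x=\pm x)\ \ge\ \mathrm{opt}(1-\delta)-o(1).$$
Here $\mathrm{opt}(1-\delta)$ is the success probability of the best estimator, with unlimited computation, after a $\delta$ fraction of the measurements is replaced by pure noise. For binary synchronization, this answers the computational side of a question of Abbe, Fan, Wang and Zhong (2020). Applications include censored block models on arbitrary graphs, $\mathbb Z_2$-synchronization with arbitrary variances, and two-community block models with arbitrary edge probabilities.

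## 1 Introduction

Maximum likelihood estimation (MLE) of binary labels from pairwise data is an instance of Max-Cut, which is NP-hard. Yet in several random models an efficient method recovers all labels as soon as the MLE does. Abbe, Fan, Wang and Zhong (2020) showed that a single eigenvector does so in the stochastic block model and in Gaussian $\mathbb Z_2$-synchronization. They ended by asking how general this agreement with the MLE is, as a way to understand the tradeoff between statistics and computation.

The known positive answers follow one pattern. One computes the threshold of a particular model, and then shows that an algorithm reaches the same constant. On a general graph we have no formula for the threshold. This paper compares an algorithm with the MLE directly, without locating the threshold.

### 1.1 A sample problem

Let $G$ be a graph on $n$ vertices and let $x$ be uniform in $\{\pm1\}^n$. On each edge $ij$ we observe $x_ix_j$, flipped independently with probability $p$. This is the censored block model of Abbe, Bandeira, Bracher and Singer (2014). *Exact recovery* means finding $\pm x$ with probability $1-o(1)$.

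**Theorem 1.1** (Special case of Theorem 2.1). *Fix $0\le p<p'<1/2$. There is a polynomial-time algorithm with the following property. On every sequence of graphs for which exact recovery is possible at noise level $p'$, it achieves exact recovery at noise level $p$.*

### 1.2 MLE, eigenvectors, and relaxations

On the complete graph, the threshold is set by the test of one label given all the others. The first-order approximation of an eigenvector computes that test, which explains why the eigenvector is optimal.

Other graphs behave differently. In a ring of weakly linked cliques, every single-vertex test can be easy while the MLE flips a whole arc.

The semidefinite relaxation (SDP) of the MLE can also fail to be tight. Take a path with Gaussian noise of variance $1/(8\log n)$, and close it into a cycle by one edge of variance $1$. The MLE succeeds. But with constant probability the last observation has the wrong sign. Rotating the SDP vectors through an angle $\pi$ along the path then gains a constant and loses only $O(\log n/n)$.

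### 1.3 An iterative perspective: contractions

Our algorithm repeatedly finds two vertices whose relative sign it can determine, and merges them. It first splits the data into a main copy, which keeps almost all the signal, and four weak copies. The weak copies locate the labels of a suitable region up to errors that are sparse in every neighborhood. The main copy then settles two labels exactly.

We cannot afford new weak copies in each round. We therefore arrange that the *choice* of the merged pair never depends on them, so the same copies can serve throughout.

### 1.4 Related works

Sharp thresholds with efficient algorithms were obtained for the stochastic block model by Abbe, Bandeira and Hall (2016) and Mossel, Neeman and Sly (2016). Hajek, Wu and Xu (2016) did the same for the censored model on Erdős–Rényi graphs. Chen, Kamath, Suh and Tse (2016) treated lines, rings, grids and small-world graphs. Gaudio, Niu and Wei (2024) and Gaudio and Jin (2026) treated geometric models.

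For deterministic graphs, Abbe et al. (2014) analyzed the SDP under a spectral gap condition. Chen, Suh and Goldsmith (2016) gave information-theoretic bounds in terms of cuts, without an efficient algorithm. Makarychev, Makarychev and Vijayaraghavan (2015) approximated the objective on arbitrary graphs. Closest to our setting, Guruswami, Hsieh, Kothari and Manohar (2023) identify the corrupted edges of an arbitrary graph of large polylogarithmic average degree, after discarding a small fraction of the edges. To our knowledge, no earlier efficient algorithm reaches the exact recovery threshold on all graphs.

Several of our tools are borrowed.

- The cut counting follows Karger and Stein (1996) and Benczúr and Karger (2015).
- The choice of region combines ideas from the decompositions of Arora, Barak and Steurer (2015) and Alev, Anari, Lau and Oveis Gharan (2018).
- Contracting a pair on which all boundary conditions agree comes from Kawarabayashi and Thorup (2011).
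- Tracking an inverse through rank-one updates is inspired by Batson, Spielman and Srivastava (2012).
- The leave-out argument adapts Zhong and Boumal (2018) and Abbe et al. (2020).

Section 2 states the main theorem, Section 3 gives applications, and Section 4 discusses limitations. The appendices contain the proofs.

### 1.5 Notations

For a function $h$ on edges, $h(F)$ is its sum over the edge set $F$. For disjoint vertex sets $S,T$, $h(S,T)$ is its sum over the edges between them. The set of edges leaving $S$ is $\partial S$. We write $x_e=x_ix_j$ for $e=ij$, and $t_+=\max(t,0)$. The letter $C$ denotes constants that may change from line to line and never depend on the graph or the channels.

## 2 Main results

### 2.1 Measurement networks

A *network* is a loopless multigraph $([n],E)$ with two probability laws $\nu_e^+,\nu_e^-$ on each edge. The labels $x$ are uniform in $\{\pm1\}^n$. Given $x$, we observe independent variables $Y_e\sim\nu_e^{x_e}$. Put $\nu_e=(\nu_e^++\nu_e^-)/2$, and write
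$$\nu_e^\pm=(1\pm r_e)\nu_e,\qquad c_e=\int r_e^2\,d\nu_e\in[0,1].$$
We call $c_e$ the *weight* of $e$.

Data of *strength* $\alpha$ have independent coordinates with laws $(1+\alpha x_er_e)\nu_e$. The observations have strength $1$. Replacing each of them, with probability $\delta$, by an uninformative sample from $\nu_e$ gives strength $1-\delta$. Let $\mathrm{opt}(\alpha)$ be the largest value of $\mathbb P(\hat x=\pm x)$ over all estimators that use data of strength $\alpha$. The MLE attains it.

The network is known to the algorithm: it is given $c_e$, can evaluate $r_e$, and can sample from $\nu_e^\pm$. We count real arithmetic operations and treat eigendecomposition as a polynomial-time operation.

### 2.2 Efficient recovery on general networks

**Theorem 2.1.** *For every $\delta\in(0,1)$ there is a randomized algorithm, running in time $(n+|E|)^{C(\delta)}$, whose output satisfies*
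$$\mathbb P(\hat x=\pm x)\ge \mathrm{opt}(1-\delta)-o(1)$$
*as $n\to\infty$, uniformly over all networks on $n$ vertices.*

There is no assumption on degrees, expansion or geometry. The channels may be asymmetric, may differ between edges, and may depend on $n$.

Call a channel *symmetric* if $r_e$ has a symmetric law under $\nu_e$. For such channels the proof also shows that the transition is sharp.

**Corollary 2.1.** *Suppose the channels are symmetric and the minimum cut weight tends to infinity. If $\liminf\mathrm{opt}(1-\delta)>0$ for some fixed $\delta>0$, then exact recovery is achievable in polynomial time.*

## 3 Applications

### 3.1 Censored block model

**Corollary 3.1.** *Fix $0\le p<p'<1/2$ and a sequence of graphs whose edge connectivity tends to infinity. If the MLE succeeds with probability bounded away from zero at noise level $p'$, then a polynomial-time algorithm succeeds with probability $1-o(1)$ at noise level $p$.*

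### 3.2 Gaussian $\mathbb Z_2$-synchronization

Suppose $Y_{ij}=x_ix_j+\sigma_{ij}W_{ij}$ on the edges of any simple graph. The $W_{ij}$ are independent standard Gaussians, and the $\sigma_{ij}>0$ are arbitrary.

**Corollary 3.2.** *For each $\delta\in(0,1)$, a polynomial-time algorithm succeeds with probability at least that of the MLE at noise levels $\sigma_{ij}/(1-\delta)$, minus $o(1)$.*

### 3.3 Inhomogeneous stochastic block model

Join $i$ and $j$ independently, with probability $p_{ij}$ if $x_i=x_j$ and $q_{ij}$ otherwise.

**Corollary 3.3.** *Suppose exact recovery is possible after $p_{ij}$ and $q_{ij}$ are each moved a fixed fraction $\delta>0$ of the way to their midpoint. Then it is achievable in polynomial time in the original model.*

This includes the classical threshold $\sqrt a-\sqrt b>\sqrt2$ for $p_{ij}=a\log n/n$ and $q_{ij}=b\log n/n$. It also includes known degree corrections, and known vertex locations in any metric space. Independent observations of single labels are covered by adding a reference vertex.

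## 4 Discussions

The algorithm is not a practical one, since its exponent is a large function of $\delta$. We do not know whether one can take $\delta=0$, dispense with knowledge of the channels, or handle more than two labels.

The restriction to pairs appears essential. From random noisy products of three labels, $O(n\log n)$ measurements determine $x$, while known polynomial-time algorithms need about $n^{3/2}$; see Guruswami et al. (2023).

## Appendix A. Outline of proofs

Feasibility at strength $1-\delta$ has two consequences. The network has few small cuts (Lemma 2). Moreover, in the main copy the truth beats every competitor that differs across a large cut, by a margin proportional to the cut's weight (Lemma 3).

With $k$ vertices left, we work at a scale $\lambda\asymp\log k$ and find a region $A$ with small boundary (Lemma 4). There are two cases.

If $A$ is small, boundedly many labelings of $A$ are compatible with the margin, and all of them agree on some pair (Lemma 5).

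If $A$ is large, it expands well enough for an SDP, followed by clipped power iterations, to leave only locally sparse errors (Lemma 6). A search of bounded size then determines two labels (Lemma 7).

On the event of Lemma 3, each round fails with probability $O(k^{-5})$. We finish by enumeration when $k\le\log n$. Lemma 6 is proved last, in Section B.7.

## Appendix B. Proofs for Section 2

### B.1 Splitting the data

**Lemma 1.** *Let $p,q>0$ with $p+q+pq\le1$. From data of known strength $\alpha$ one can generate two data sets of strengths $p\alpha$ and $q\alpha$ that are independent given $x$.*

*Proof.* Drop the edge index and put $s=\alpha x_e$. The desired density with respect to $\nu\otimes\nu$ is
$$(1+psr(y))(1+qsr(y'))=p(1+sr(y))+q(1+sr(y'))+(1-p-q)\Big(1+\frac{pq\alpha^2r(y)r(y')}{1-p-q}\Big).$$
This is a mixture of three laws. The first two put the observation in one coordinate and a sample from $\nu$ in the other. The third does not involve $x$. To sample it, draw $y\sim\nu$ and then $y'$ from the appropriate mixture of $\nu^\pm$. ∎

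Apply the lemma with $(p,q)=(1-\delta/2,\delta/4)$, and split the second output into four by two levels of splitting with $p=q=1/3$. We obtain a *main copy* of strength $\alpha_1=1-\delta/2$ and four *weak copies* of strength $\gamma=\delta/36$.

Put $\alpha_0=1-\delta$. On the main copy define
$$J_e=\log\frac{1+\alpha_0r_e}{1-\alpha_0r_e},\qquad w_e=x_eJ_e.$$
On each weak copy define $Z_e=r_e/\gamma$, so that $\mathbb EZ_e=c_ex_e$. From now on probabilities are conditional on $x$, except in Lemma 2.

The variables $w_e$ and $Z_e$ are bounded by $C$. The absolute values of their means, and their second moments, are at most $Cc_e$. For $w_e$ this follows from $J_e=2\alpha_0r_e+O(|r_e|^3)$ and $\int r_e\,d\nu_e=0$. Hence for each fixed real $t$,
$$\mathbb Ee^{tX_e}\le e^{C_tc_e},\qquad X_e\in\{w_e,\ w_e^2,\ Z_e^2\}.\tag{1}$$

### B.2 Consequences of feasibility

Fix $p_0>0$ and assume $\mathrm{opt}(\alpha_0)\ge p_0$. The algorithm will not depend on $p_0$.

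**Lemma 2.** *There are $C_0=C_0(\delta)$, and $t_0\ge1$ and $C_1$ depending on $\delta,p_0$, with the following properties.*

*(i) Let $s\ge t_0$. Start from the partition $\{[n]\}$ and repeatedly split a part into two sets joined by weight less than $s$. The result has at most $e^{C_0s}$ parts.*

*(ii) $\sum_{S\subseteq[n]}e^{-C_0c(\partial S)}\le C_1$.*

*Proof.* (i) By Jensen's inequality, the Hellinger affinity of the two laws of an edge at strength $\alpha_0$ is $\int(1-\alpha_0^2r_e^2)^{1/2}d\nu_e\ge e^{-Cc_e}$. Fix this $C\ge1$.

Suppose there are $N=\lceil e^{9Ct}\rceil$ disjoint nonempty sets, each with boundary weight at most $t$. By averaging, we can choose $j=\lfloor N^{1/3}\rfloor$ of them so that the edges between chosen sets have total weight at most $tN^{-1/3}$. Replace the observations on those edges by pure noise. By the $\chi^2$ bound, this changes the law by at most $(\exp(tN^{-1/3})-1)^{1/2}$ in total variation.

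Reveal all labels outside the chosen sets, and the labels within each chosen set up to sign. What remains is $j$ independent binary tests, each with Bayes error at least $e^{-2Ct}/4$. Thus
$$\mathrm{opt}(\alpha_0)\le\exp(-je^{-2Ct}/4)+(\exp(tN^{-1/3})-1)^{1/2}.$$
This is below $p_0$ for $t\ge t_0$, a contradiction.

A partition as in (i) with $N'$ parts has weight less than $sN'$ between parts. At least half of the parts therefore have boundary weight at most $4s$. So $N'\le2e^{36Cs}\le e^{C's}$, with $C'=37C$.

(ii) Let $s_j=2^jt_0$ for $j\ge0$. Construct nested partitions $\Pi_j$ by splitting as long as possible with threshold $s_j$. Each part of $\Pi_j$ has internal minimum cut at least $s_j$.

Within each part of $\Pi_j$, contract the parts of $\Pi_{j+1}$. Glue the resulting graphs together at one vertex. This gives a graph $G_j$ with minimum cut at least $s_j$ and at most $e^{2C's_j}$ vertices.

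A graph with $N$ vertices and minimum cut at least $s$ has at most $N^{2i}$ cuts of weight at most $is$, for each integer $i\ge1$ (Karger and Stein, 1996). With $\vartheta=8C'+2$, it follows that
$$\sum_{F\text{ a cut of }G_j}e^{-\vartheta c(F)}\le1+e^{-s_j},$$
where the empty cut is included. The same bound holds for the sum of $e^{-2\vartheta c(F)}$ over any coset of the cut space. Indeed, if $F_0$ is the lightest member of the coset, then $c(F\triangle F_0)\le2c(F)$.

Let $\Sigma_j$ be the sum, over labelings modulo flips of parts of $\Pi_j$, of $e^{-2\vartheta c(F)}$, where $F$ consists of the disagreeing edges inside those parts. Fix a labeling modulo flips of parts of $\Pi_{j+1}$. As its extensions vary, their disagreeing edges in $G_j$ run through one coset of the cut space. Hence $\Sigma_j\le(1+e^{-s_j})\Sigma_{j+1}$. Since $\Sigma_j=1$ for large $j$,
$$\sum_Se^{-2\vartheta c(\partial S)}\le2^{|\Pi_0|}\prod_j(1+e^{-s_j})\le C_1.$$
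Take $C_0=2\vartheta$. ∎

By (1) with $t=\pm20C_0/\eta$, for each $\eta>0$ there is $C_\eta\ge1$ such that every fixed edge set $F$ satisfies
$$\mathbb P\big(|w(F)|>C_\eta c(F)+\eta y\big)\le2e^{-20C_0y},\qquad y\ge0.\tag{2}$$
Let $\mathcal X$ be the set of $x$ for which the MLE at strength $\alpha_0$ is correct with probability at least $p_0$. Ties are broken by a fixed order.

**Lemma 3.** *There is $\varepsilon=\varepsilon(\delta)>0$ with the following property. Fix $\eta>0$ and a sequence $\Lambda_n\to\infty$. Uniformly over $x\in\mathcal X$, with probability $1-o(1)$,*
$$w(\partial S)\ge\varepsilon c(\partial S)\quad\text{whenever }c(\partial S)\ge\Lambda_n,\tag{3}$$
$$|w(S,T)|\le C_\eta c(S,T)+\eta\big(c(\partial S)+c(\partial T)+\Lambda_n\big)\quad\text{for all disjoint }S,T.\tag{4}$$

*Proof.* Inequality (4) follows from (2), Lemma 2(ii) and a union bound.

For (3), consider the sets with $c(\partial S)\ge\Lambda_n$. Let $\Phi$ be the minimum of $w(\partial S)/c(\partial S)$ over them, attained at $S_*$. Let $\Gamma$ be the maximum of $\sum_{e\in\partial S}w_e^2/c(\partial S)$. By (1) and Lemma 2(ii), $\mathbb P(\Gamma>C+y)\le C_1e^{-y\Lambda_n}$, so $\mathbb E\Gamma=O(1)$.

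Resampling $w_e$ to $w_e'$ raises $\Phi$ by at most $\mathbf 1\{e\in\partial S_*\}|w_e-w_e'|/c(\partial S_*)$. The one-sided Efron–Stein inequality therefore gives $\operatorname{Var}\Phi=O(1/\Lambda_n)$.

Next, replace each main observation, with probability $p=(\alpha_1-\alpha_0)/(\alpha_1+\alpha_0)$, by a sample from $(1-\alpha_0x_er_e)\nu_e$. The new data have strength $\alpha_0$. Their scores $\tilde w$ are log-likelihood ratios, so the MLE fails if $\tilde w(\partial S_*)<0$.

The mean of a replaced score is minus a Kullback–Leibler divergence. By the Hellinger bound it is at most $-\alpha_0^2c_e$. Set $\varepsilon=p\alpha_0^2/3$. Given main data with $\Phi<2\varepsilon$, the variable $\tilde w(\partial S_*)$ has mean at most $-\varepsilon c(\partial S_*)$ and variance at most $(\Gamma+C)c(\partial S_*)$. Chebyshev's inequality gives
$$p_0\le\mathbb P(\Phi\ge2\varepsilon)+o(1).$$
Since $\operatorname{Var}\Phi\to0$, we conclude that $\mathbb P(\Phi\ge\varepsilon)\to1$. ∎

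Take $\Lambda_n=(\log\log n)/(8C_0)$. Let $\mathcal G$ be the event that (3) holds and that (4) holds for the three values of $\eta$ used below.

### B.3 Choosing a region

The algorithm maintains a partition of $[n]$ into blocks, with relative labels fixed inside each block. Regard the blocks as a vertex set $V$ of size $k>\log n$, and let $x_u$ be the label of a representative of block $u$.

For two blocks, let $c_{uv}$ be the total weight between them. Let $J_{uv}$ and $Z_{uv}$ be the corresponding sums of scores, with signs adjusted by the relative labels. If these labels are correct, then $x_ux_vJ_{uv}=w(u,v)$, and (3) and (4) apply to subsets of $V$.

We now describe one round, assuming that earlier rounds were correct and that $k$ is large. Set
$$\lambda=\frac{\log k}{2C_0}\ge4\Lambda_n.$$
A *$\theta$-cluster* is a vertex set that is connected through pairs with $c_{uv}\ge\theta\lambda$.

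**Constants.** We choose the following in order. Each depends only on $\delta$.

1. Choose $Q\ge8$ so that the following consequence of Bernstein's inequality holds. A sum $\sum_{e\in F}\pm Z_e$ with fixed signs, with $c(F)\ge Q\lambda/2$ and mean at least $c(F)/2$, is positive with probability at least $1-k^{-10}$.
2. Choose $q_0\ge2Q+1$ as in the proof of Lemma 5.
3. Choose $\eta_1$ and then $\theta_1$ with $q_0^3(C_{\eta_1}\theta_1+2\eta_1)\le\varepsilon/32$.
4. Put $C_2=q_0^2(1+q_0/\theta_1)^{q_0}$ and $q_1=\max(10q_0,\,8QC_2/\theta_1)$.
5. Choose $\eta_2$ and then $\theta_2\le\theta_1$ with $q_1^3(C_{\eta_2}\theta_2+2\eta_2)\le\varepsilon/4$.
6. Put $\beta=\min\{1/(5q_1),\,\theta_2/(40C_2)\}$.
7. Take $K$ from Lemma 6, and put $\theta_3=\min\{\theta_2,\,\theta_1/K,\,1/(2K^2)\}$.

We analyze the round under the following condition, which Section B.6 justifies.

**(I)** *The weak copies, and the main observations on pairs with $c_{uv}<\theta_2\lambda$, are independent and have their original laws.*

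If some $c_{uv}>Q\lambda$, merge the first such pair using the sign of $Z_{uv}$ in the first weak copy. This is correct with probability at least $1-k^{-10}$. Assume from now on that there is no such pair.

Split $V$ along cuts of weight less than $\lambda$ as long as possible, and mark one vertex in each part. By Lemma 2(i) there are at most $\sqrt k$ marks. Define
$$b(S)=c(\partial S)+3Q\lambda\cdot\#\{\text{marks in }S\},\qquad d_v=b(\{v\}).$$
We call $d(S)=\sum_{v\in S}d_v$ the *volume* of $S$. A set with $c(\partial S)<\lambda$ is a union of parts. Hence $b(S)\ge\lambda$ for every nonempty $S$, and $k\lambda\le d(V)\le k^3$.

For $\lambda\le s\le k^3$, define the decreasing function
$$\psi(s)=\beta\Big[\Big(\frac\lambda s\Big)^{1/3}+4-\frac{\log s}{\log k}\Big]\in[\beta,5\beta].$$
A set $S$ of volume $s$ is *admissible* if $s\ge q_0\lambda$ and $b(S)\le Q\lambda+s\psi(s)$. The set $V$ is admissible, since $b(V)\le3Q\lambda\sqrt k$.

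For an admissible set $A$, write $a=d(A)$. Let $L$ be the weighted Laplacian of the graph induced on $A$, and let $D=\operatorname{diag}(d_v)_{v\in A}$. Put
$$P=I-\tfrac12D^{-1}L,\qquad p_t(u,v)=P^t(u,v)/d_v.$$
The *test sets* of $A$ are its nonempty proper subsets of the following kinds, together with their complements in $A$:

- sets of at most $10K$ vertices;
- superlevel sets of $p_t(u,\cdot)$, for $u\in A$ and $t\le k^3$;
- superlevel sets of a second eigenvector of $P$.

Start from $A=V$. While $a>q_1\lambda$ and some test set is admissible, replace $A$ by the first such set. This takes polynomial time and uses no observations. Call the final region *small* if $a\le q_1\lambda$, and *large* otherwise.

**Lemma 4.** *Let $A$ be large and let $S$ be a test set of volume $s\le a/2$. Then*
$$c(S,A\setminus S)\ge s\varphi(s)+\frac\lambda4,\qquad\text{where}\quad\varphi(s)=\frac\beta{10}\Big(\frac\lambda s\Big)^{1/3}+\frac{\beta\log(a/s)}{2\log k}.$$
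*If $s\ge q_0\lambda$, then also $c(S,A\setminus S)\ge Q\lambda/2$.*

*Proof.* The set $A\setminus S$ has volume at least $q_0\lambda$ and is not admissible. So $b(A\setminus S)>Q\lambda+(a-s)\psi(a)$, and
$$2c(S,A\setminus S)=b(S)+b(A\setminus S)-b(A)\ge b(S)-s\psi(a).$$
If $s\ge q_0\lambda$, then $b(S)>Q\lambda+s\psi(s)$. Otherwise $b(S)\ge\lambda\ge\lambda/2+s\psi(s)$. Finally, $\psi(s)-\psi(a)\ge2\varphi(s)$, because $1-2^{-1/3}>1/5$. ∎

### B.4 Small regions

**Lemma 5.** *Suppose $A$ is small and $\mathcal G$ holds. One can find distinct $u,v\in A$ and compute $x_ux_v$, reading only the scores $J$ on pairs in $A$ of weight at least $\theta_2\lambda$.*

*Proof.* We have $|A|\le q_1$ and $b(A)\le2Q\lambda$. Thus $A$ contains no mark, and $c(\partial T)\ge\lambda$ for every nonempty $T\subseteq A$.

Let $C_*=C_\eta$ for $\eta=\varepsilon/(16Q)$. Fix the sign at one vertex of $A$. Call $z\in\{\pm1\}^A$ *plausible* if every nonempty proper $T\subset A$ satisfies
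$$\sum_{\substack{u\in T,\ v\in A\setminus T\\c_{uv}\ge\theta_2\lambda}}J_{uv}z_uz_v\ \ge\ \frac\varepsilon2c(\partial T)-C_*c(T,A^c).\tag{5}$$

The truth is plausible. Indeed, $w(\partial T)\ge\varepsilon c(\partial T)$ by (3). By (4), $|w(T,A^c)|\le C_*c(T,A^c)+\varepsilon c(\partial T)/4$. By (4) with $\eta_2$, the omitted pairs contribute at most $\varepsilon\lambda/4$ in absolute value.

Suppose two plausible labelings differ exactly on $T\ne\emptyset$. Adding their inequalities (5) gives $\varepsilon c(\partial T)\le2C_*c(T,A^c)$. With $h=4C_*Q/\varepsilon$, this implies
$$c(\partial T)\le h\lambda,\qquad\frac{c(T,A^c)}{c(A,A^c)}\ge\frac1h.\tag{6}$$

Let $\mathcal T$ be the family of sets on which plausible labelings differ from the truth. If $\mathcal T$ shatters $2^j$ points, some $j$ members of $\mathcal T$ cut $A$ into at least $2^j$ atoms. Summing the boundary weights of the atoms gives $2^j\le2jh+2Q$. So the VC dimension of $\mathcal T$ is bounded in terms of $h$ and $Q$.

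A family of VC dimension $d$ whose pairwise symmetric differences have probability at least $1/h$, under some probability measure, has at most $e(d+1)(2eh)^d$ members (Haussler, 1995). By (6), $|\mathcal T|\le N_0$, where $N_0$ depends only on $h$ and $Q$.

Choose $q_0>2Q+2N_0h+1$. The pairs inside $A$ that are cut by some member of $\mathcal T$ have total weight at most $N_0h\lambda$. All pairs inside $A$ have total weight $(a-b(A))/2>N_0h\lambda$. Hence all plausible labelings give the same relative sign to some pair. Enumerate them and take the first such pair. ∎

### B.5 Large regions

Let $A$ be large. Put $K_A=q_0$ if $a\le10K\lambda$, and $K_A=K$ otherwise. In both cases $K_A\lambda\le a/10$.

**Lemma 6** (Locally sparse errors). *If the constant $K\ge q_0$ is large enough, the following holds. From the first three weak copies one can compute $\tilde x\in\{\pm1\}^A$ in polynomial time. There is a sign $\sigma$, determined by $x$ and those copies, such that $\mathcal E=\{v:\tilde x_v\ne\sigma x_v\}$ satisfies*
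$$\mathbb P\big(\mu(\mathcal E)>K_A\lambda\big)=O(k^{-5})$$
*for every fixed measure $\mu$ on $A$ with $\mu_v\le d_v$ and $\mu(A)\le\lambda^2$.*

**Lemma 7.** *One can choose two vertices of $A$ without using observations, and estimate their relative sign in polynomial time. Outside an event of probability $O(k^{-5})$, the estimate is correct whenever $\mathcal G$ holds.*

*Proof.* **Choice of vertices.** Put $\theta_A=\theta_1$ if $b(A)\le2Q\lambda$. Otherwise put $\theta_A=\theta_2$; in that case admissibility gives $b(A)\le10\beta a$.

A *port* is a vertex $v\in A$ with $c(v,A^c)\ge\theta_A\lambda$. Call $u\in A$ *sheltered* if no $\theta_1$-cluster in $A$ of volume less than $q_0\lambda$ contains both $u$ and a port.

Such a cluster has fewer than $q_0$ vertices, each lying in at most $q_0/\theta_1$ pairs of weight at least $\theta_1\lambda$. So the clusters through one port cover volume at most $C_2\lambda$. The unsheltered vertices therefore have volume at most $C_2b(A)/\theta_A\le a/4$.

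Since $b(A)\le a/4$, every vertex has $d_v\le(a+b(A))/2\le5a/8$. Hence at least two vertices are sheltered, and we choose the first two. It suffices to compute $\sigma x_u$ for a sheltered $u$. By symmetry, assume $\sigma=1$.

**The decision rule.** Call a pair in $A$ *heavy* if its weight is at least $\theta_3\lambda$, and *light* otherwise. Let $\mathcal C$ be the family of $\theta_3$-clusters in $A$ that contain $u$ and have volume at most $2K_A\lambda$. Let $W$ consist of $u$, these clusters, and their heavy neighbors. Both $|\mathcal C|$ and $|W|$ are bounded.

Let $Z$ denote the fourth weak copy. For $z\in\{\pm1\}^W$, $T\in\mathcal C$ and $X\in\{J,Z\}$, put
$$F_X(z,T)=\sum_{v\in T}z_v\Big(\sum_{\substack{v'\in A\setminus T\\vv'\text{ heavy}}}X_{vv'}z_{v'}+\sum_{\substack{v'\in A\setminus T\\vv'\text{ light}}}X_{vv'}\tilde x_{v'}\Big).$$
Search for a labeling $z$ with the following properties, and return $z_u$.

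(a) The set where $z$ differs from $\tilde x$ has volume at most $K_A\lambda$.

(b) $F_Z(z,T)>0$ for all $T\in\mathcal C$ with $d(T)\ge q_0\lambda$.

(c) $F_J(z,T)\ge\varepsilon\lambda/8$ for all $\theta_1$-clusters $T\in\mathcal C$ with $d(T)<q_0\lambda$.

**The truth qualifies.** Lemma 6 with $\mu_v=\min(d_v,2K_A\lambda)\mathbf 1_W(v)$ gives (a).

For $v\in W$ with $d_v\le2K_A\lambda$, apply Lemma 6 with $\mu_{v'}=c_{vv'}/\theta_3$ on light pairs. It shows that the light pairs from $v$ to $\mathcal E$ have weight at most $K\theta_3\lambda$.

Let $F_T$ be the set of edges in light pairs between $T$ and $\mathcal E\setminus T$. In (b), we have $c(F_T)\le2K^2\theta_3\lambda\le\lambda$, while $c(T,A\setminus T)\ge Q\lambda/2$ by Lemma 4. Given $\tilde x$, the mean of $F_Z(x,T)$ is $c(T,A\setminus T)-2c(F_T)$. So (b) follows from the choice of $Q$.

For (c), write
$$F_J(x,T)=w(\partial T)-w(T,A^c)-2w(F_T).$$
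The first term is at least $\varepsilon\lambda/4$, by (3) and Lemma 4.

We have $c(F_T)\le q_0\theta_1\lambda$. By (I), the scores on light pairs are independent of $\tilde x$. So (2), with $\eta=\eta_1$ and $y=\lambda$, gives $|w(F_T)|\le\varepsilon\lambda/32$ outside probability $2k^{-10}$.

Since $T$ contains no port, $c(T,A^c)\le q_0\theta_1\lambda$. If $b(A)\le2Q\lambda$, then (4) with $\eta_1$ gives $|w(T,A^c)|\le\varepsilon\lambda/32$. Otherwise every pair from $T$ to $A^c$ has weight below $\theta_2\lambda$, and the same bound follows from (I) and (2). This proves (c). We have used boundedly many events, each failing with probability $O(k^{-5})$.

**Every qualifying labeling is right at $u$.** Suppose $z$ qualifies and $z_u\ne x_u$. By (a), the set $\{v\in W:z_v\ne x_v\}$ has volume at most $2K_A\lambda$. Within it, let $T'$ be the maximal $\theta_3$-cluster containing $u$, and let $T\subseteq T'$ be the maximal $\theta_1$-cluster containing $u$.

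All terms cancel in $F_Z(z,T')+F_Z(x,T')$. Hence (b) forces $d(T')<q_0\lambda$.

In $F_J(z,T)+F_J(x,T)$, only heavy pairs between $T$ and $T'\setminus T$ survive. There are at most $q_0^2$ of them, each of weight below $\theta_1\lambda$. By (4) with $\eta_1$, each has $|J_{vv'}|\le\varepsilon\lambda/(32q_0^2)$. The sum is thus at most $\varepsilon\lambda/16$, which contradicts (c). ∎

### B.6 Proofs of Theorem 2.1 and Corollary 2.1

*Proof of Theorem 2.1.* Run the rounds until $k\le\log n$, stopping with an arbitrary output if a search fails. Then generate data of strength $\alpha_0$ from the observations. Among the $2^k\le n$ labelings compatible with the blocks, return the one of largest likelihood for these data, with ties broken by the fixed order. The total running time is polynomial.

Fix $p_0>0$, assume $\mathrm{opt}(\alpha_0)\ge p_0$, and condition on $x\in\mathcal X$. Consider an *ideal process* that chooses pairs by the algorithm's rules but always merges them with the true sign. The algorithm follows this process until its first failure.

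The ideal process reads observations only in Lemma 5. There it reads only the main copy, and only on pairs of weight at least $\theta_2\lambda$. Weights increase under merging, and $\lambda$ decreases. So a current pair of weight below $\theta_2\lambda$ contains no observation read earlier. Each decision to read depends only on earlier readings. Conditional on these readings, (I) therefore holds in every round of the ideal process.

By Lemmas 3, 5 and 7, the probability that some round fails is at most
$$\mathbb P(\mathcal G^c)+\sum_{k>\log n}O(k^{-5})=o(1).$$
If no round fails and the MLE at strength $\alpha_0$ is correct, then the output is correct. Averaging over $x$, and using the definition of $\mathcal X$, we obtain
$$\mathbb P(\hat x=\pm x)\ge\mathrm{opt}(\alpha_0)-p_0-o(1).$$
This bound is trivial when $\mathrm{opt}(\alpha_0)<p_0$. Since $p_0$ is arbitrary, the theorem follows. ∎

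*Proof of Corollary 2.1.* For small fixed $p_0$, the set $\mathcal X$ is nonempty. For symmetric channels the law of $(w_e)$ does not depend on $x$, so Lemma 3 holds for every $x$. Apply it with $\Lambda_n$ equal to the minimum cut weight. Then $\pm x$ are the only maximizers of $\sum_eJ_ez_e$, with probability $1-o(1)$. Thus $\mathrm{opt}(1-\delta/2)\to1$, and Theorem 2.1 applies with $\delta/2$. ∎

### B.7 Proof of Lemma 6

In the analysis we change signs so that $x\equiv1$. Constants may now depend on $\beta$, but not on $K$.

If $a\le10K\lambda$, maximize $\sum Z_{uv}z_uz_v$ over $\{\pm1\}^A$ by enumeration. Every nonempty proper subset is a test set. By Lemma 4 and the choice of $Q$, outside probability $O(k^{-10})$, every cut with both sides of volume at least $q_0\lambda$ has positive score. The maximizer then has error volume below $q_0\lambda$, up to sign, as required.

Assume from now on that $a>10K\lambda$. We use the inner product $\langle f,g\rangle=\sum_vd_vf_vg_v$ and its norm. The Markov operator $P$ is self-adjoint, $0\preceq P\preceq I$, and $\langle f,(I-P)f\rangle=f^\top Lf/2$.

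**Lemma 8.** *The spectral gap of $P$ is at least $1/(C\log^2k)$, and*
$$p_t(u,u)-1/a\le C\lambda^{-1}(1+t)^{-3/2}.\tag{7}$$
*For each fixed $\rho\in(0,1]$, with $\kappa_0=\beta^2\rho^2/64$,*
$$p_t(u,v)\le2e^{-\kappa_0t}/\lambda+4k^\rho/a,\qquad t\le k^3.\tag{8}$$

*Proof.* We use the sweep form of Cheeger's inequality. If $f\ge0$ and each set $S=\{f>y\}$, $y\ge0$, has $c(S,A\setminus S)\ge\phi\,d(S)$, then $f^\top Lf\ge\phi^2\|f\|^2/2$. Its standard consequence for a second eigenvector, combined with Lemma 4, shows that the gap is at least
$$\varphi(a/2)^2/4\ge C^{-1}\max\{(\lambda/a)^{2/3},\ \log^{-2}k\}.$$

Put $h_t=p_t(u,\cdot)$ and $H_t=\|h_t\|^2=p_{2t}(u,u)$. The sequence $H_t$ is nonincreasing, and $H_0\le1/\lambda$. The function $f=(h_t-H_t/4)_+$ has support of volume at most $4/H_t$, and $\|f\|^2\ge H_t/2$. Also $f^\top Lf\le h_t^\top Lh_t$. Thus, while $H_t\ge8/a$ and $t\le k^3$,
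$$H_{t+1}\le H_t-\tfrac12h_t^\top Lh_t\le H_t\big(1-\varphi(4/H_t)^2/8\big).$$

The first term of $\varphi$ gives $H_t\le C\lambda^{-1}(1+t)^{-3/2}$ until $H_t<8/a$. That happens by time $C(a/\lambda)^{2/3}\le k^3$. Afterwards $H_t-1/a$ decays at the rate of the gap. This proves (7), with odd times following by monotonicity.

The second term of $\varphi$ is at least $\beta\rho/2$ while $H_t\ge4k^\rho/a$. Since $p_t(u,v)\le\max_uH_{\lfloor t/2\rfloor}$, this proves (8). ∎

**Lemma 9** (Initialization). *There is a constant $\rho\in(0,1]$ such that the following holds for large $K$. From the first weak copy one can compute $y^0\in\{\pm1\}^A$ in polynomial time. With probability at least $1-k^{-10}$, its error volume, up to sign, is at most $K\lambda$ if $a\le k^{4\rho}$, and at most $ak^{-3\rho}$ otherwise.*

*Proof.* Maximize $\sum_{u<v}Z_{uv}X_{uv}$, to additive accuracy $1$, over positive semidefinite matrices with unit diagonal. Call the result $\hat X$. For an original edge $e$ joining two blocks of $A$, let $\chi_e\in\mathbb R^A$ be its signed incidence vector. Put $\Delta_e(X)=\chi_e^\top X\chi_e\in[0,4]$. Comparison with $\mathbf 1\mathbf 1^\top$ gives $\sum_eZ_e\Delta_e(\hat X)\le2$.

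**A diagonal correction.** Fix $o\in A$ and start from $\Theta=L/16+\lambda\mathbf 1_o\mathbf 1_o^\top$. Write $G_v=(\Theta^{-1})_{vv}$. Initially $G_v$ equals $1/\lambda$ plus $16$ times the effective resistance from $v$ to $o$. For a vector $g$ with zero sum,
$$g^\top L^+g=\tfrac12\sum_{t\ge0}\sum_{u,v}g_ug_v\big(p_t(u,v)-1/a\big).\tag{9}$$
So (7) shows that initially $G_v\le R:=C/\lambda$, where we take $C\ge1$.

Process the edges one at a time. For edge $e$, add $\xi_e\chi_e\chi_e^\top$ to $\Theta$, where $\xi_e=Z_e-15c_e/16$. Then, while some $G_v>2R$, add $R^{-1}\mathbf 1_v\mathbf 1_v^\top$. Such a *correction* lowers $G_v$ below $R$ and raises no other diagonal entry of the inverse.

Before each edge, $R_e:=\chi_e^\top\Theta^{-1}\chi_e\le8R=o(1)$. Since $\xi_e$ is bounded, $\Theta$ stays positive definite. Put $\omega=(\Theta^{-1}\chi_e)_v^2\le16R^2$. By the Sherman–Morrison formula, the edge changes $G_v$ by
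$$I_e=-\frac{\xi_e\omega}{1+\xi_eR_e}.$$
Conditional on the past,
$$|I_e|\le CR^2,\qquad\mathbb EI_e\le\omega c_e\big(-\tfrac1{16}+CR\big),\qquad\mathbb EI_e^2\le CR^2\omega c_e.$$
Hence $\mathbb Ee^{\vartheta I_e}\le1$ for $\vartheta=1/(C'R^2)$, with $C'$ a large constant.

The potential $\sum_ve^{\vartheta G_v}$ starts at or below $|A|e^{\vartheta R}$. Edge updates do not increase its expectation. Each correction lowers it by at least $e^{2\vartheta R}/2$. So the expected number of corrections is at most $2|A|e^{-\vartheta R}\le2|A|k^{-4\rho}$, for a constant $\rho\in(0,1]$.

At the end we have a nonnegative diagonal matrix $D'$ with
$$L/8+\sum_e(Z_e-c_e)\chi_e\chi_e^\top+D'\succ0,\qquad\mathbb E\operatorname{tr}D'\le\lambda+2ak^{-4\rho}.\tag{10}$$

**An energy bound.** Put $E_0=C''(\lambda+ak^{-4\rho})$. Let $\Psi$ be the supremum of $\sum_e(c_e-Z_e)\Delta_e(X)$ over feasible $X$ with $\operatorname{tr}LX\le E_0$. By (10), $\mathbb E\Psi\le E_0/8+\mathbb E\operatorname{tr}D'$.

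We use Talagrand's inequality (Klein and Rio, 2005). A supremum $\Psi$ of sums of independent centered terms, with terms bounded by $B$ and sums of variance at most $v$, is at most $2\mathbb E\Psi+C(\sqrt{vt}+Bt)$ with probability at least $1-e^{-t}$. Here $B\le C$ and $v\le CE_0$. For large $C''$, we get $\Psi\le E_0/2$ with probability at least $1-k^{-10}$.

On this event $\operatorname{tr}L\hat X\le E_0$. Otherwise, some $X$ on the segment from $\mathbf 1\mathbf 1^\top$ to $\hat X$ would have $\operatorname{tr}LX=E_0$. It would satisfy $2\ge\sum_eZ_e\Delta_e(X)\ge E_0/2$, which is impossible.

**Rounding.** Write $\hat X$ as the Gram matrix of unit vectors $U_v$, with $d$-weighted mean $\bar U$. Let $S=\{v:|U_v-\bar U|\ge1/4\}$. The spectral gap gives $d(S)\le CE_0\log^2k$.

For a second bound, note that $\|U-P^tU\|^2\le tE_0/2$. By Cauchy–Schwarz, (9) and (7),
$$|(P^tU)_v-\bar U|^2\le\frac{E_0}2\sum_{j\ge2t}\big(p_j(v,v)-1/a\big)\le\frac{CE_0}{\lambda\sqrt t}.$$
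Taking $t$ to be a large multiple of $(E_0/\lambda)^2$ gives $d(S)\le CE_0^3/\lambda^2$.

Thus $d(S)\le K\lambda$ if $a\le k^{4\rho}$, and $d(S)\le ak^{-3\rho}$ otherwise. In either case $d(S)<a/10$.

Choose $u$ for which $\{v:|\hat X_{uv}|\ge7/8\}$ has volume at least $0.9a$; every $u\notin S$ qualifies. Set $y^0_v=\operatorname{sgn}\hat X_{uv}$. For some sign $\sigma$ and some $v_0\notin S$, we have $|\sigma U_u-U_{v_0}|\le1/2$. Every $v\notin S$ then has $|\sigma U_u-U_v|\le1$, so $y_v^0=\sigma$. ∎

If $a\le k^{4\rho}$, take $\tilde x=y^0$, and Lemma 6 follows. The next lemma treats the remaining case.

**Lemma 10** (Clipped power iterations). *Let $a>k^{4\rho}$, and fix $y^0$ with error volume at most $ak^{-3\rho}$. From $y^0$ and the second and third weak copies one can compute $\tilde x$ as required in Lemma 6.*

*Proof.* We may assume $\sigma=1$. Call a set *negligible* if its volume is at most $ak^{-2\rho}$.

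At time $t_1=\lceil3\kappa_0^{-1}\log k\rceil$, (8) gives $p_{t_1}\le5k^\rho/a$. So $\langle f,P^{t_1}f\rangle\le5k^{-\rho}\|f\|^2$ whenever $f$ has negligible support. Put $\kappa=\kappa_0\rho/4$. Jensen's inequality for the spectral measure yields, for such $f$,
$$\langle f,P^jf\rangle\le e^{-\kappa j}\|f\|^2,\qquad j\le t_1.\tag{11}$$

Let $m$ be a large integer constant, $g=m^{-2}$, and $\ell=\lceil C_3m^4\rceil$. The constant $C_3$ depends only on $\delta$ and is fixed in Step 4. We take $m$ so large that $g<\kappa/2$, $6\ell^2e^{-\kappa m}<g^3$, and the numerical inequalities below hold. Then we choose a small constant $\tau>0$.

**The iteration.** Define a matrix $M$ by $M_{uu}=P_{uu}$ and, for $u\ne v$,
$$2d_uM_{uv}=\begin{cases}Z_{uv},&c_{uv}<\tau\lambda,\\c_{uv}\operatorname{sgn}Z_{uv},&c_{uv}\ge\tau\lambda.\end{cases}$$
Use the second copy above the diagonal and the third below it, so that the rows are independent.

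Write $M=P+N-N'$. Here $N$ is the centered noise on pairs of the first kind, and $N'\ge0$ accounts for wrong signs on pairs of the second kind. Entrywise, $|P-N'|=P$.

Vertices with $d_u>ak^{-3\rho}$ are correct in $y^0$, and we freeze them. At all other vertices set
$$y^{t+1}=\operatorname{clip}_{[-1,1]}\big((1+g)My^t\big).$$
Output $\tilde x=\operatorname{sgn}y^{t_*}$, where $t_*=\lceil\log^2k\rceil$.

**Step 1: the noise has small norm.** We claim that, for small $\tau$,
$$\|N\|\le g/(32m\ell)\quad\text{with probability at least }1-k^{-20}.\tag{12}$$
Let $p=\lceil20\log k\rceil$. By symmetrization, the $L^{2p}$ norm of $\|N\|$ is at most $C$ times that of the spectral norm of a conditionally Gaussian matrix. Its entries are independent, with variances $s_{uv}/(d_ud_v)$. Here $s_{uv}$ is the sum of $Z_e^2$ over the edges of the pair if $c_{uv}<\tau\lambda$, and zero otherwise.

For a Gaussian matrix with independent centered entries, this norm is at most $C(\varsigma+\varsigma_*\sqrt p)$. Here $\varsigma^2$ is the largest row or column sum of the variances, and $\varsigma_*^2$ is the largest variance. This is the bound of Bandeira and van Handel (2016) combined with Gaussian concentration.

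By (1), $\|\sum_{e\in F}Z_e^2\|_{L^p}\le(C_tc(F)+p)/t$ for each fixed $t>0$. A maximum over $k^2$ terms costs a bounded factor in $L^p$. Since $d_v\ge\lambda$ and $p\asymp\lambda$, the $L^{2p}$ norm of $\|N\|$ is at most
$$C\lambda^{-1/2}+C\big((C_t\tau+1)/t\big)^{1/2}.$$
Take $t$ large and then $\tau$ small. Markov's inequality gives (12).

**Step 2: a pointwise bound on the error.** Let $B_t$ be the set of unfrozen $u$ with $|(Ny^t)_u|+(N'\mathbf 1)_u>g/8$. Let $\mathcal H_t$ be the event that the bound in (12) holds and
$$\|P^m\mathbf 1_{B_j}\|_\infty\le g^3\quad\text{for all }j<t.$$

Put $f^t=\mathbf 1-y^t$. For unfrozen $u\notin B_t$,
$$(1+g)(My^t)_u\ge1+3g/4-(1+g)(Pf^t)_u.\tag{13}$$
Therefore $f^{t+1}\le2\cdot\mathbf 1_{B_t}+((1+g)Pf^t-3g/4)_+$. Define
$$\phi^t=2\sum_{j<\min(m,t)}(1+g)^jP^j\mathbf 1_{B_{t-1-j}},\qquad\zeta^0=f^0,\quad\zeta^{t+1}=\big((1+g)P\zeta^t-g/2\big)_+.$$
Since $(1+g)^m\le2$, on $\mathcal H_t$ we have $(1+g)P\phi^t\le\phi^{t+1}-2\cdot\mathbf 1_{B_t}+4g^3$. As $4g^3\le g/4$, induction gives
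$$f^t\le\phi^t+\zeta^t\quad\text{on }\mathcal H_t.\tag{14}$$

We have $\|\zeta^0\|^2\le4ak^{-3\rho}$, and the support of $\zeta^{t+1}$ has volume at most $16\|\zeta^t\|^2/g^2$. Inductively these supports are negligible, because (11) and Cauchy–Schwarz for the form $\langle\cdot,P\cdot\rangle$ give
$$\|\zeta^{t+1}\|^2\le(1+g)\langle\zeta^{t+1},P\zeta^t\rangle\le e^{-\kappa/2}\|\zeta^{t+1}\|\,\|\zeta^t\|.$$
At time $t_*$ the support has volume below $\lambda$, so $\zeta^{t_*}=0$.

**Step 3: leaving rows out.** Call a set *thin* if it is the union of a negligible set and a set $S$ with $\|P^m\mathbf 1_S\|_\infty\le1/100$.

A function $f$ supported on either piece has $\langle f,P^mf\rangle\le\|f\|^2/100$. For the first piece use (11). For the second use $2|f_uf_v|\le f_u^2+f_v^2$. So a function with thin support has $\langle f,P^mf\rangle\le\|f\|^2/50$. By Jensen's inequality,
$$\langle f,Pf\rangle\le50^{-1/m}\|f\|^2\le(1-3/m)\|f\|^2.\tag{15}$$

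Fix a set $T$ of unfrozen vertices with $d(T)\le ak^{-3\rho}$. Let $y^{t,T}$ follow the same iteration from $y^0$, except that its coordinates in $T$ are set to $1$ at every update. It is independent of the rows of $M$ indexed by $T$. Put $z^t=y^t-y^{t,T}$. We claim that, on $\mathcal H_t$,
$$z^t\text{ has thin support, and }\|z^t\|\le2m\sqrt{d(T)}.\tag{16}$$

This holds at $t=0$. Assume it at time $t$, and work on $\mathcal H_{t+1}$. By (13) and (14), both updates equal $1$ outside
$$\big(B_t\cup\{P\phi^t>g/16\}\big)\ \cup\ \big(T\cup\{P\zeta^t>g/16\}\cup\{|Mz^t|>g/4\}\big).$$
The first bracket $S$ satisfies $P^m\mathbf 1_S\le g^3+(16/g)\cdot4mg^3\le1/100$. The second has volume $O(ak^{-3\rho})$, by Markov's inequality and $\|M\|\le2$. So $z^{t+1}$ has thin support.

Off $T$, we have $|z^{t+1}|\le(1+g)(P|z^t|+|Nz^t|)$. Take the inner product with $|z^{t+1}|\mathbf 1_{A\setminus T}$, and use (15) and (12). This gives
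$$\|z^{t+1}\|\le(1+g)(1-2/m)\|z^t\|+2\sqrt{d(T)}\le(1-1/m)\|z^t\|+2\sqrt{d(T)},$$
which proves (16).

**Step 4: bad rows rarely occur together.** For any fixed $y\in[-1,1]^A$,
$$\mathbb P\big(|(Ny)_u|+(N'\mathbf 1)_u>g/16\big)\le e^{-g^2d_u/C},\tag{17}$$
where $C$ depends only on $\delta$. For $N$ this is Bernstein's inequality.

For $N'$, a pair has the wrong sign with probability at most $e^{-c_{uv}/C}$. At most $d_u/(\tau\lambda)$ pairs in row $u$ are of the second kind. Hence $\mathbb E\exp(d_u(N'\mathbf 1)_u/C)\le2^{d_u/(\tau\lambda)}=e^{o(d_u)}$, and Markov's inequality completes (17).

Choose $C_3$ so that $g^2\ell\lambda/C\ge30\log k$ in (17). Let $T$ be either one unfrozen vertex with $d_u\ge\ell\lambda$, or a set of $\ell$ vertices each with $d_u<\ell\lambda$. Then $d(T)\le ak^{-3\rho}$, and $d(T)/d_u\le\ell^2$ for $u\in T$.

On $\mathcal H_t$, (12) and (16) give $|(Nz^t)_u|\le g/16$ for $u\in T$. Apply (17) to the independent rows in $T$, conditional on $y^{t,T}$. We obtain
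$$\mathbb P(T\subseteq B_t,\ \mathcal H_t)\le k^{-30}.\tag{18}$$

Fix a measure $\mu\le d$. By (18), on $\mathcal H_t$ and outside probability $k^{-29}$, every vertex of $B_t$ has $\mu_v<\ell\lambda$. If also $\mu(B_t)\ge2\ell^2\lambda$, then the sum of $\prod_i\mu_{v_i}$ over ordered $\ell$-tuples of distinct vertices of $B_t$ is at least $(\mu(B_t)/2)^\ell$. Markov's inequality and (18) now show that, on $\mathcal H_t$ and outside probability $2k^{-20}$,
$$\mu(B_t)\le2\ell^2\lambda+2\mu(A)k^{-10/\ell}.\tag{19}$$

By (8), we may take $\mu=\tfrac13\lambda e^{\kappa m}P^m(u,\cdot)$ in (19). This gives $(P^m\mathbf 1_{B_t})_u\le6\ell^2e^{-\kappa m}+o(1)\le g^3$. A union bound over $u$ and $t$ shows that $\mathcal H_{t_*}$ fails with probability $O(k^{-18})$.

Finally, on $\mathcal H_{t_*}$ we have $\mathbf 1_{\mathcal E}\le f^{t_*}\le\phi^{t_*}$. Let $\mu$ be as in Lemma 6. Each $\mu P^j$ is again bounded by $d$ and has mass at most $\lambda^2$. By (19), outside probability $O(k^{-18})$,
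$$\mu(\mathcal E)\le4\sum_{j<m}(\mu P^j)(B_{t_*-1-j})\le9m\ell^2\lambda.$$
Taking $K\ge9m\ell^2$ proves Lemma 10, and with it Lemma 6. ∎

## Appendix C. Proofs for Section 3

*Theorem 1.1 and Corollary 3.1.* The channel is symmetric, with $c_e=(1-2p)^2$. Strength $1-\delta$ corresponds to flip probability $p+\delta(1/2-p)$. Choose $\delta$ to make this equal to $p'$, and apply Theorem 2.1 and Corollary 2.1. ∎

*Corollary 3.2.* Add noise where needed so that $\sigma_{ij}^2\ge1/n$. On the affected edges, the observed signs remain correct with probability $1-o(1)$, even at noise $\sigma_{ij}/(1-\delta)$. So the benchmark changes by $o(1)$.

Using a Brownian bridge, split each observation into $n^5$ independent $N(\mu x_e,1)$ variables, where $\mu=n^{-5/2}/\sigma_{ij}\le n^{-2}$. Apply Theorem 2.1 to these parallel edges.

At strength $1-\delta$, each piece is a Gaussian location mixture with mean $(1-\delta)\mu x_e$. Its $\chi^2$ divergence from $N((1-\delta)\mu x_e,1)$ is $\mathbb Ee^{UU'}-1=O(\mu^4)$, where $U,U'$ are independent copies of the centered location. These divergences sum to $O(1/n)$. Hence $\mathrm{opt}(1-\delta)$ is within $o(1)$ of the optimal success probability at noise levels $\sigma_{ij}/(1-\delta)$. ∎

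*Corollary 3.3.* Take the complete graph, with $\nu_{ij}^+=\mathrm{Bernoulli}(p_{ij})$ and $\nu_{ij}^-=\mathrm{Bernoulli}(q_{ij})$. Strength $1-\delta$ is exactly the perturbed model, so Theorem 2.1 applies. ∎
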